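# A single random permutation forces convergence to the Brown measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be an $n\times n$ complex matrix of bounded norm whose rows and columns keep a fixed amount of mass outside their largest entries. Let $\Pi$ be a uniform random permutation matrix. We prove that the eigenvalue distribution of $\Pi B$ converges to the Brown measure of its limit in $*$-moments, and we prove a similar theorem for $B+\Pi$. No sparsity, integrality, smoothness or independence of the entries is assumed. Consequences include the limiting spectral law of random digraphs with prescribed bounded degrees at least two, a single ring theorem for permutations, and the limiting law of every weighted sum of random permutation matrices. The oriented Kesten–McKay law is a special case.

## 1. Introduction

Write $\mu_P$ for the empirical eigenvalue distribution of a matrix $P$. Random matrices $P_n$ *converge in $*$-moments* to an element $p$ of a tracial von Neumann algebra $(\mathcal N,\varphi)$ if the normalized trace of every word in $P_n,P_n^*$ converges in probability to the trace of that word in $p,p^*$. The natural candidate for the limit of $\mu_{P_n}$ is then the Brown measure [Br]
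$$\mu_p=\frac1{2\pi}\nabla_z^2\,\lim_{\eta\downarrow0}\tfrac12\varphi\big(\log(|p-z|^2+\eta^2)\big).$$
This candidate can be wrong, because $P_n-z$ may have extremely small singular values. The basic question is how much randomness makes it right.

### Previous results

For independent entries, the main results are the circular law [TV] and the limiting law for Bernoulli matrices of constant mean degree [SSS]. For continuous invariant randomness, they include the single ring theorem [GKZ, RV] and the laws for sums of Haar unitaries [BD] and polynomials in Ginibre matrices [Ha].

Less is known when the randomness comes from permutations. Adamczak, Chafaï and Wolff [ACW] proved the circular law, under moment assumptions, when all $n^2$ entries are shuffled. Motivated by a conjecture of Bordenave and Chafaï [BC], Cook [C1] proved it for dense random regular digraphs with independent edge weights. Unweighted regular digraphs of growing degree were treated in [C2, LLTTY].

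The strongest result so far is due to He and Huang [HH], who proved the oriented Kesten–McKay law for random regular digraphs of fixed degree. Their proof uses integrality of the entries, finite-field estimates, and the local law of [AD].

For irregular bounded degree sequences [Co, BZ], and for $\Pi B$ and $B+\Pi$ with general sparse bistochastic $B$ [BQZ, Ti], there are bounds on the second eigenvalue. To our knowledge, convergence of the eigenvalue distribution was open for these models.

### New results

Call an $n\times n$ matrix **$\kappa$-branching** if every row and column has Euclidean norm at least $\kappa$ after its largest entry is deleted. We allow $n^{1/3}$ exceptional rows and $n^{1/3}$ exceptional columns.

**Theorem.** *Fix $K,\kappa>0$. Let $\Pi_n$ be a uniform permutation matrix, and let $B_n$ be deterministic with $\|B_n\|\le K$. Consider either of two models.*

*(a) $P_n=\Pi_nB_n$, where $B_n$ is $\kappa$-branching.*

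*(b) $P_n=B_n+\Pi_n$, where for all but $n^{1/3}$ indices $x$, we have $(B_n)_{xx}=0$ and both row $x$ and column $x$ of $B_n$ have norm at least $\kappa$.*

*Then for every $R>0$,*
$$\lim_{\eta\downarrow0}\limsup_{n\to\infty}\ \mathbb E\int_{|z|\le R}\Big[\frac1{2n}\log\det(|P_n-z|^2+\eta^2)-\frac1n\log|\det(P_n-z)|\Big]d^2z=0.\tag{1}$$
*Consequently, if $P_n$ converges in $*$-moments to $p$, then $\mu_{P_n}\to\mu_p$ weakly in probability. This consequence also holds if $B_n$ is random, is independent of $\Pi_n$, and satisfies the hypotheses with probability tending to one.*

In particular, the conclusion holds for **every bounded branching random matrix with exchangeable rows**.

**Corollary A (prescribed degrees).** *Take in- and out-degree sequences with equal sums and values in $\{2,\dots,\Delta\}$, whose joint empirical distribution converges. Consider the directed configuration model, or the uniform simple digraph, with these degrees. Give the edges i.i.d. complex weights, possibly constant, whose modulus is bounded above and away from zero. The eigenvalue distribution of the weighted adjacency matrix converges in probability to the Brown measure of the corresponding operator on the limiting Galton–Watson tree. The same holds for the transition matrix of simple random walk.*

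Constant degrees and unit weights give a new proof of the law of [HH]. Random weights give a fixed-degree counterpart of [C1].

**Corollary B (single ring theorem for permutations).** *In model (a), suppose that $(B_n^*B_n)^k$ and $(B_nB_n^*)^k$ have constant diagonals for every $k$, as they do for circulant matrices. Suppose the singular value distribution of $B_n$ tends to $\nu$. Then $\mu_{\Pi_nB_n}\to\mu_{uh}$ in probability, where $h\ge0$ has law $\nu$ and $u$ is a Haar unitary free from $h$.*

The measure $\mu_{uh}$ was computed in [HL]. It is the limit in the single ring theorem for Haar unitary matrices.

**Corollary C (sums of permutations).** *Let $\Pi^{(0)},\dots,\Pi^{(d)}$ be independent uniform permutation matrices and $u_0,\dots,u_d$ free Haar unitaries. For every noncommutative $*$-polynomial $Q$, the eigenvalue distribution of $\Pi^{(0)}+Q(\Pi^{(1)},\dots,\Pi^{(d)})$ converges in probability to the Brown measure of $u_0+Q(u_1,\dots,u_d)$. By scaling, the same holds for every sum $\sum c_i\Pi^{(i)}$ with $c_i\in\mathbb C$.*

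Branching cannot be weakened to a lower bound on the row and column norms. Let $B$ be diagonal, with $m=\lfloor n^{1/3}\rfloor$ zeros and $n-m$ ones. Then $\Pi B$ converges in $*$-moments to a Haar unitary. Its nonzero eigenvalues come from cycles avoiding all the zeros, and these have expected total length $(n-m)/(m+1)$. Hence $\mu_{\Pi B}\to\delta_0$.

We do not treat unbounded norms, degrees zero and one, or arbitrary polynomials in permutations.

### Method

We combine a probabilistic principle with a deterministic one.

- An approximate eigenvector cannot take many values on one part of its coordinates and few values on the rest. Such a vector would let us encode the permutation too efficiently (Section 4).
- For every bounded matrix, very accurate approximate eigenvectors must take many values somewhere, except for a small set of spectral parameters (Section 5).

So these vectors take many values almost everywhere. Random transpositions then control all singular values but the smallest (Section 6). The smallest faces a parity obstruction: if $B$ is real orthogonal, then $\Pi B-1$ is singular for at least half of all permutations. Section 7 excludes this obstruction at typical spectral parameters.

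## 2. Setup

Let $\sigma$ be a uniform permutation of $[n]$, and put $(\Pi u)_x=u_{\sigma x}$. After rescaling, and replacing $\Pi$ by its inverse in (a), the models take the following form.

- (a) $P=\Pi^{-1}B$ with $\|B\|\le1/4$. Put $A=B$ and $\zeta=z$.
- (b) $P=B-\zeta\Pi$ with a constant $\zeta<0$ and $\|B\|+|\zeta|\le1/4$. Put $A=B-z$.

In both cases define
$$M=M_\sigma=A-\zeta\Pi,\qquad G=M^{-1}.$$
Thus $M$ equals $\Pi(P-z)$ or $P-z$. Row $x$ of $M$ depends on $\sigma$ only through $\sigma x$. The transpose $M^T$ is a matrix of the same kind, built from $B^T$ and $\sigma^{-1}$.

Fix $z_0\in(0,1/4)$. Until Section 8, $z$ is uniform on the annulus $\mathcal A=\{z_0\le|z|\le1/2\}$ and independent of $\sigma$. Constants $c,C$ may depend on $K,\kappa,z_0$, and $n$ is large. On $\mathcal A$ we have $\|A\|,\|M\|\le1$ and $c\le|\zeta|\le1/2$, and $A$ is $\kappa'$-branching for a constant $\kappa'>0$.

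Write the singular values of $M$ as $e^{-T_i}$, with $T_1\ge\dots\ge T_n\ge0$, and put
$$Y=\frac1n\sum_iT_i=-\frac1n\log|\det M|.$$
A statement holds *whp on $\mathcal E$* if the probability that $\mathcal E$ occurs and the statement fails tends to zero. For a matrix $X$, let $X_J$ be its columns in $J$ and $X_{I,J}$ its submatrix on $I\times J$.

For $u\in\mathbb C^m$, let
$$\chi_r(u)=m^{-2}\,\#\{(y,y'):|u_y-u_{y'}|\le r\}.$$
Call $u$ **$(q,\delta,r)$-clustered** if some $q$ discs of radius $r$ contain all but $\delta m$ of its coordinates. By Cauchy–Schwarz, this implies
$$\chi_{2r}(u)\ge(1-\delta)^2/q.\tag{2}$$

We use four elementary facts.

**(F1)** If a polynomial $f$ has degree $d$ and leading coefficient of modulus one, then $\int_{\mathbb C}(\log^-|f|)^2\le Cd^2$. To see this, factor $f$ and use Minkowski's inequality. In particular $\mathbb EY^2\le C$.

**(F2)** Let $F=\log\sum_i|f_i|^2$, where the $f_i$ are polynomials of degree at most $n$, not all zero. Let $F^\rho(z)$ be the average of $F$ on the disc of radius $\rho$ about $z$. Then
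$$F^\rho\ge F,\qquad\int_{\mathbb C}(F^\rho-F)\le C\rho^2n.$$
Indeed, $\nabla^2F$ is a positive measure of mass at most $4\pi n$, and $F^\rho-F$ is its convolution with a nonnegative kernel of integral $\rho^2/8$.

**(F3)** Let $\mathcal F$ consist of all functions $(F-F')/(2n)$ with values in $[0,2]$, where $n$ is arbitrary and $F,F'$ are as in (F2). Then $\mathcal F$ is totally bounded in $L^1(\mathcal A)$. Indeed, each $\psi\in\mathcal F$ is within $C\rho^2$ of $\psi^\rho$, which is bounded and $C/\rho$-Lipschitz.

**(F4)** Suppose $\|Xv\|\ge\eta\|v\|$ on a subspace of codimension at most $j$. By the min–max principle, every $v$ lies within $\|Xv\|/\eta$ of the span of the $j$ lowest eigenvectors of $X^*X$. We call this span the *bottom $j$-space* of $X$, breaking ties by a fixed rule.

## 3. Expansion

This is the only place where branching is used.

**Lemma 1.** *There is $c_0\in(0,1)$ such that, for each $z\in\mathcal A$, the following holds with probability at least $1-Ce^{-c\sqrt n}$. Every $U\subset[n]$ with $s:=\min(|U|,n-|U|)\ge\sqrt n$ satisfies*
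$$\sum_{x:\,\sigma x\notin U}\ \sum_{y\in U}|A_{xy}|^2\ge c_0s.$$

**Proof.** *Reduction to graphs.* Put $w_{xy}=\min(1,2|A_{xy}|^2/\kappa'^2)$. In each exceptional row or column, raise to $1$ the two entries with $y-x\in\{0,1\}$ modulo $n$. This adds only $4n^{1/3}=o(s)$ to the total weight.

All row and column sums now lie in $[2,\Delta]$ for an integer constant $\Delta$. By total unimodularity of bipartite incidence matrices, $w$ is a convex combination of $0/1$ matrices $H$ with row and column sums in $[2,\Delta]$.

It suffices to prove the lemma for each fixed $H$ in place of $(|A_{xy}|^2)$. Markov's inequality then shows that, with the required probability, at least half the convex combination satisfies the bound.

View $H$ as a bipartite graph, and write $\Gamma$ for neighborhoods. The sum to be bounded is at least $|\sigma\Gamma(U)\setminus U|$.

*Small sets.* We show, for a small constant $\epsilon_0$, that
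$$|\sigma\Gamma(U)\setminus U|>|U|/(2\Delta)\qquad\text{whenever }\sqrt n\le|U|\le\epsilon_0n.\tag{3}$$
Suppose this fails. Put $X=\Gamma(U)$ and $r=|X|$, so that $2|U|/\Delta\le r\le\Delta|U|$. Then $\sigma$ maps at least $3r/4$ elements of $X$ into $\Gamma(X)$. For a fixed $X$, this has probability at most $2^r(\Delta r/n)^{3r/4}$.

Join two rows if they have a common neighbor. This graph has degree at most $\Delta^2$, and its restriction to $X$ has no isolated vertex. So $X$ has a dominating subset of size at most $r/2$, and there are at most $C^r(n/r)^{r/2}$ choices of $X$. The union bound is $(C(r/n)^{1/4})^r\le2^{-r}$ when $\epsilon_0$ is small. Summing over $r$ proves (3).

Transposition handles the sets with $\sqrt n\le n-|U|\le\epsilon_0n$.

*Other sets.* Let $\epsilon_0n\le|U|\le(1-\epsilon_0)n$. Suppose $E=\sigma\Gamma(U)\setminus U$ has size at most $\beta n/(2\Delta)$, where $\beta<\epsilon_0$ is a constant to be chosen. Take $U_0\subset U$ of size $\lceil\beta n\rceil$, and let $V$ be the smallest solution of
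$$V=U_0\cup(\sigma\Gamma(V)\setminus E).$$
Then $V\subset U$ and $|V\triangle\sigma\Gamma(V)|\le2\beta n$. By (3), $|V|>\epsilon_0n$.

For fixed $V$, the set $\sigma\Gamma(V)$ is uniform among sets of its size. So the expected number of sets $V$ of size $pn$ with $|V\triangle\sigma\Gamma(V)|\le2\beta n$ is at most
$$e^{\omega(\beta)n}\,\mathbb P\big(|\Gamma(V')|\le pn+2\beta n\big).$$
Here $V'$ is a uniform set of size $pn$, and $\omega(\beta)\to0$ as $\beta\to0$.

Every row has two neighbors, so $\mathbb E|\Gamma(V')|\ge pn+p(1-p)n$. By Azuma's inequality, the last probability is at most $e^{-cn}$, uniformly for $p\in[\epsilon_0,1-\epsilon_0]$ and small $\beta$. Choose $\beta$ with $\omega(\beta)<c/2$. ∎

## 4. Approximate solutions have no gaps

The next lemma says that a small subspace is unlikely to contain a vector that reveals a random permutation. Its proof adapts the double sampling idea of Vapnik and Chervonenkis.

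**Lemma 2.** *Let $L\subset\mathbb C^m\times\mathbb C^m$ be a fixed subspace of dimension at most $m/8$, and let $\tau$ be a uniform permutation of $[m]$. The probability that there exist $w\in\mathbb C^m$ and $r>0$ with*
$$\operatorname{dist}\big((w\circ\tau,w),L\big)\le r\sqrt m/100,\qquad\chi_r(w)\le\rho,$$
*is at most $(C\rho^{1/4})^m$.*

**Proof.** We may assume $r=1$ and $1/m\le\rho\le1/32$. Put $\ell=\lfloor1/(16\rho)\rfloor$. Independently of $\tau$, partition $[m]$ uniformly into blocks of prescribed sizes in $[\ell,2\ell)$.

Suppose the event occurs. Choose a witness $w$ depending only on $\tau$, and let $(a',w')\in L$ be nearest to $(w\circ\tau,w)$. Call $x$ *clean* if
$$|a'_x-w_{\tau x}|\le\tfrac14,\qquad|w'_{\tau x}-w_{\tau x}|\le\tfrac14,$$
and no other $x'$ in its block has $|w_{\tau x}-w_{\tau x'}|\le1$.

The displayed conditions fail for fewer than $m/100$ indices. The expected number failing the last condition is at most $\rho m^2\cdot2\ell/m\le m/8$. So, with conditional probability at least $1/2$, at least half the indices are clean. For clean $x,x'$ in one block,
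$$|a'_x-w'_{\tau x'}|\le\tfrac12\iff x=x'.$$

Now condition on the blocks and their images under $\tau$. At least $(\ell/e)^m$ equally likely permutations remain. One with at least $m/2$ clean indices is determined by three pieces of data.

1. The clean set and its image. There are at most $4^m$ choices.
2. Its values on the other indices. There are at most $(2\ell)^{m/2}$ choices.
3. The signs of the quadratics $|a'_x-w'_y|^2-1/4$ on $L$, for $y$ in the image of the block of $x$.

By the Warren–Pollack–Roy bound [Ma, Theorem 6.2.1], $N$ real quadratics in $d\le N$ real variables have at most $(CN/d)^d$ sign patterns. Here $N\le2\ell m$ and $d\le m/4$, so item 3 has at most $(C\ell)^{m/4}$ choices. The probability of the event is therefore at most
$$2\cdot4^m(2\ell)^{m/2}(C\ell)^{m/4}(e/\ell)^m\le(C\rho^{1/4})^m.\qquad∎$$

**Lemma 3.** *There are constants $\theta\in(0,1)$ and $C_1\ge1$ such that, for each $z\in\mathcal A$, the following event $\mathcal G$ has probability at least $1-Ce^{-c\sqrt n}$. If $M$ is invertible, there is no vector $u$, radius $r>0$ and partition*
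$$[n]=U\sqcup E\sqcup V_1\sqcup\dots\sqcup V_q\qquad(q\ge1)$$
*satisfying (i)–(iii), where $s=\min(|U|,n-|U|)$ and $\xi=r\sqrt n\,e^{-C_1(1+Y)n/s}$.*

*(i) $s\ge\sqrt n$ and $|E|+q\le\theta s$.*

*(ii) $u$ is within $\xi$ of a vector constant on each $V_i$, and $Mu$ is within $\xi$ of a vector with at most two nonzero coordinates.*

*(iii) At most $(s/n)^{C_1}q^{-C_1n/s}n^2$ pairs $(y,y')\in U^2$ satisfy $|u_y-u_{y'}|\le r$.*

**Proof.** Assume the conclusion of Lemma 1, and suppose such data exist. Put $\theta=c_0/100$ and $m=\lfloor c_0s/3\rfloor$. We find $m$ rows of $M$ that are not needed to confine $u$ to a small subspace.

Let $X=\{x:\sigma x\notin U\}$, so that $M_{X,U}=A_{X,U}$. Choose a random set $Q$ of $|U|$ rows with probabilities
$$|\det M_{Q,U}|^2/\det(M_U^*M_U).$$
Its inclusion probabilities are the diagonal entries of the projection onto the range of $M_U$. This projection dominates $M_UM_U^*$, so Lemma 1 gives $\mathbb E|Q\cap X|\ge c_0s$.

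Since $|Q\cap X|\le s$, we have $|Q\cap X|\ge c_0s/2$ with probability at least $c_0/2$. Also $\det(M_U^*M_U)\ge|\det M|^2$, and there are at most $2^n$ sets $Q$. Hence some $Q$ satisfies
$$|Q\cap X|\ge c_0s/2,\qquad|\det M_{Q,U}|\ge e^{-(1+Y)n}.$$
At most $\theta s$ singular values of $M_{Q,U}$ are then below $\eta=e^{-(1+Y)n/(\theta s)}$.

We have $|\sigma^{-1}U\setminus Q|=|Q\cap X|$. Choose $O\subset\sigma^{-1}U\setminus Q$ of size $m$, avoiding the two exceptional rows in (ii). Let $Q'$ be $Q$ without those two rows.

Let $\mathcal V$ be the space of vectors constant on each $V_i$. It contains $\mathbb C^U$ with codimension at most $\theta s$. So the map $v\mapsto(Mv)_{Q'}$ on $\mathcal V$ is bounded below by $\eta$ on a subspace of codimension at most $2\theta s+2\le\lfloor m/8\rfloor$. Let $L_0$ be its bottom $\lfloor m/8\rfloor$-space. By (ii) and (F4), $\operatorname{dist}(u,L_0)\le3\xi/\eta$.

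Define
$$L=\{(\zeta^{-1}(Av)_O,\ v_{\sigma O}):v\in L_0\},\qquad\tau=\sigma|_O,\qquad w=u_{\sigma O}.$$
Since $w\circ\tau=\zeta^{-1}(Au-Mu)_O$, for large $C_1$ we have
$$\operatorname{dist}((w\circ\tau,w),L)\le C\xi/\eta\le r\sqrt m/100.$$
Since $\sigma O\subset U$, condition (iii) gives $\chi_r(w)\le C(s/n)^{C_1-2}q^{-C_1n/s}$.

Now fix the partition, $Q'$ and $O$, and condition only on $\sigma|_{O^c}$. Because $Q'\cap O=\emptyset$, the space $L$ is determined, while $\tau$ is a uniform bijection. So Lemma 2 applies.

For given $s$ and $q$, there are at most $(Cn/s)^{Cs}q^n$ choices of the partition, $Q'$ and $O$. Since $s/n\le1/2$ and $m\ge c_0s/4$, the union bound is at most $2^{-s}q^{-2}$ when $C_1$ is large. Sum over $q$ and $s\ge\sqrt n$. ∎

**Lemma 4.** *For every $\delta\in(0,1/2)$ there is $q$ such that the following holds for large $n$ on $\mathcal G\cap\{Y\le\log n\}$. If $Mu$ is within $r$ of a vector with at most two nonzero coordinates, and $\chi_r(u)\ge\delta$, then $u$ is $(q,\delta,re^{\sqrt n})$-clustered.*

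**Proof.** Define
$$r_j=re^{j\log^2n},\qquad q_0=1,\qquad\rho_j=(\delta/2)^{C_1}q_j^{-2C_1/\delta},\qquad q_{j+1}=q_j+\lceil1/\rho_j\rceil.$$
Let $m_j$ be the largest number of coordinates covered by $q_j$ discs of radius $r_j$. Then $m_0\ge\delta n$.

Suppose $m_j<(1-\delta)n$. Partition the covered indices into $V_1,\dots,V_{q_j}$ according to their discs. Let $E$ consist of the uncovered $y$ for which more than $\rho_jn$ coordinates lie within $r_{j+1}/2$ of $u_y$. Let $U$ be the remaining indices.

Taking a maximal separated subset shows that $1/\rho_j$ discs of radius $r_{j+1}$ cover the coordinates in $E$. Thus $m_{j+1}\ge m_j+|E|$.

If $|E|\le\theta\delta n/4$, then $s\ge\delta n/2$, and this partition contradicts Lemma 3 with radius $r_{j+1}/2$. Hence $m_{j+1}\ge m_j+\theta\delta n/4$. The process ends within $4/(\theta\delta)$ steps. ∎

## 5. Approximate eigenvectors at typical spectral parameters

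The next two lemmas are deterministic. They hold for every matrix $P$ with $\|P\|\le1/4$.

**Lemma 5.** *There is an absolute constant $C_2$ with the following property. Let $0<\gamma\le1/5$, $1\le k\le n$, and $T=\gamma n/k\ge C_2\log(2n/k)$. Let $S$ be an $n\times n$ matrix with*
$$\|S\|\le1,\qquad\det(S_J^*S_J)\ge4^{-|J|}e^{-\gamma^2n}\quad\text{for all }J.$$
*Let $Z$ be the set of $z\in\mathcal A$ for which some set of at most $\gamma^5n$ columns of $(P-z)S$ forms a matrix with at least $k$ singular values $\le e^{-T}$. Then $\operatorname{area}(Z)\le C_2\gamma$.*

**Proof.** We may assume $k\le\gamma^5n$. Put $\eta=e^{-T}$, $\Lambda=(P-z)S$ and $D=\{|z|\le0.7\}$, and define
$$\Omega_J=\Lambda_J^*\Lambda_J+\eta^2,\qquad F_J=\log\det\Omega_J.$$
By Cauchy–Binet, (F2) applies to $F_J$. On $D$ we have $\Omega_J\preceq I$, so $F_J\le0$.

Moreover $\det\Omega_J\ge\det(S_J^*S_J)|f(z)|^2$, where $f$ is the characteristic polynomial of the compression of $P$ to the range of $S_J$. By (F1),
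$$\int_DF_J\ge-C(|J|+\gamma^2n).\tag{4}$$
For $x\in J$ put $h_{J,x}=F_{J\setminus\{x\}}-F_J=\log(\Omega_J^{-1})_{xx}$, which is nonnegative on $D$. Jacobi's identity and Hadamard's inequality give, for $I\subset J$,
$$F_{J\setminus I}-F_J=\log\det(\Omega_J^{-1})_{I,I}\le\sum_{x\in I}h_{J,x}.\tag{5}$$

*Step 1: random deletion.* Delete $m=\lceil k/(4\gamma^5)\rceil$ indices from $[n]$, one at a time and uniformly. By (4), $\int_DF_J$ increases by at most $Cn$ in total. So for some $j<m$, the random set $J$ left after $j$ deletions satisfies
$$\mathbb E\sum_{x\in J}\int_Dh_{J,x}\le Cn^2/m\le C\gamma^4nT.$$
Let $J_*=\{x\in J:\int_Dh_{J,x}>\pi\gamma^2T/8\}$. Then $\mathbb E|J_*|\le C\gamma^2n$.

Let $Z_J\subset\mathcal A$ be the set where $\Lambda_J$ has at least $k/2$ singular values $\le\eta$. For $z\in Z$, the expected number of deleted indices in a witnessing set of columns is at most $k/4$. Thus $z\in Z_J$ with probability at least $1/2$, and
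$$\operatorname{area}(Z)\le2\,\mathbb E\operatorname{area}(Z_J).$$

If $\Lambda_{J_*}$ has more than $k/4$ singular values $\le\sqrt\eta$, then $F_{J_*}\le-kT/8=-\gamma n/8$. By (4), these $z$ have expected area at most $C\gamma$. Consider any other $z\in Z_J$.

*Step 2: a large gain outside $J_*$.* Put $k'=\lceil k/4\rceil$. The spectral subspace of $\Lambda_J^*\Lambda_J$ for $[0,\eta^2]$ contains a $k'$-dimensional subspace $W$ on which $\|\Lambda_{J_*}u_{J_*}\|\ge\sqrt\eta\|u_{J_*}\|$. For $u\in W$,
$$\sqrt\eta\,\|u_{J_*}\|\le\eta\|u\|+\|u_{J\setminus J_*}\|,\qquad\text{so}\qquad\|u_{J\setminus J_*}\|\ge\tfrac14\sqrt\eta\,\|u\|.$$
The projection onto $W$, compressed to $J\setminus J_*$, therefore has $k'$ eigenvalues at least $\eta/16$. One of its principal $k'$-minors is at least $(\eta/16)^{k'}/\binom n{k'}$.

Also $\Omega_J^{-1}$ dominates $(2\eta^2)^{-1}$ times that projection. Hence some $I\subset J\setminus J_*$ of size $k'$ satisfies
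$$F_{J\setminus I}(z)-F_J(z)\ge k'(T-\log32)-\log\tbinom n{k'}\ge k'T/2.$$

*Step 3: subharmonicity.* By (F2), (5) and the definition of $J_*$,
$$F_{J\setminus I}(z)\le F_{J\setminus I}^\gamma(z)\le F_J^\gamma(z)+k'T/8.$$
Thus $F_J^\gamma(z)-F_J(z)\ge3k'T/8\ge3\gamma n/32$. By (F2), this happens on area at most $C\gamma$. ∎

**Lemma 6.** *For all $\epsilon,\beta\in(0,1)$ there is $\delta>0$ such that the following holds for every $q$ and all $n\ge n_0(\epsilon,\beta,q)$. Fix a vector $g\ne0$, and put $u(z)=(P-z)^{-1}g/\|(P-z)^{-1}g\|$. Then the set*
$$Z=\{z\in\mathcal A:\ \|(P-z)u(z)\|\le e^{-\epsilon n}\text{ and }u(z)\text{ is }(q,\delta,e^{-\epsilon n})\text{-clustered}\}$$
*has area at most $\beta$.*

**Proof.** The task is to make the clusters independent of $z$. For each $z\in Z$, choose the covering discs measurably. Call an index *regular* if it is uncovered on a subset of $Z$ of area at most $\sqrt\delta$. At most $\sqrt\delta n$ indices are irregular.

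Write $x\sim y$ if $|u_x(z)-u_y(z)|\le e^{-\epsilon n/2}$ for all $z\in Z$ outside a set of area $3\sqrt\delta$.

*Claim.* There is $\ell'=\ell'(q,\delta,\epsilon)$ such that any $\ell'$ regular indices include distinct $x,y$ with $x\sim y$.

Since $u(z)$ is proportional to the polynomial vector $\operatorname{adj}(P-z)g$, the functions
$$\psi_{xy}=\frac1{2n}\log\big(1+e^{2\epsilon n}|u_x-u_y|^2\big)$$
belong to $\mathcal F$. Put $\ell=2q+2$. By (F3), partition $\mathcal F$ into finitely many classes of $L^1$-diameter at most $\epsilon\sqrt\delta/(4\ell^2)$. Color each pair $\{x,y\}$ by the class of $\psi_{xy}$. If $\ell'$ is large, Ramsey's theorem gives a monochromatic set $x_1,\dots,x_\ell$.

Outside area $\sqrt\delta$, all the $\psi_{x_ix_j}$ are within $\epsilon/4$ of $\psi_{x_1x_2}$. Outside a further area $2\sqrt\delta$ in $Z$, at least $q+1$ of the $x_i$ are covered. Two of these share a disc, so their $\psi$ is at most $(\log5)/(2n)\le\epsilon/4$. Hence $\psi_{x_1x_2}\le\epsilon/2$ at all remaining points of $Z$. This proves the claim.

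Choose a maximal family of pairwise unrelated regular indices $y_i$. It has fewer than $\ell'$ members. Partition the regular indices into classes $V_i\ni y_i$ with $x\sim y_i$ for $x\in V_i$.

Let $2S$ be the identity matrix with column $y_i$ replaced by $\mathbf 1_{V_i}/\sqrt{|V_i|}$, for each $i$. Then $\|S\|\le1$. Also $S$ is triangular when the $y_i$ are listed first, so $\det(S_J^*S_J)\ge4^{-|J|}n^{-\ell'}$.

Let $J(z)$ consist of the irregular indices, the $y_i$, and those $x\in V_i$ with $|u_x-u_{y_i}|>e^{-\epsilon n/2}$. Then $\int_Z|J(z)|\le5\sqrt\delta n$ for large $n$. The vector $u(z)$ is within $\sqrt ne^{-\epsilon n/2}$ of the range of $S_{J(z)}$. So $(P-z)S_{J(z)}$ has a singular value at most $4\sqrt ne^{-\epsilon n/2}$.

For any fixed $\gamma<\epsilon/5$, Markov's inequality and Lemma 5 with $k=1$ now give
$$\operatorname{area}(Z)\le C_2\gamma+5\sqrt\delta/\gamma^5.$$
Choose $\gamma$ small, and then $\delta$ small. ∎

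We return to the random model.

**Proposition 7.** *Let $g$ be a random unit vector such that $(\sigma,g)$ is independent of $z$. For all $\epsilon,\delta\in(0,1)$, whp on $\{\|Gg\|\ge e^{\epsilon n}\}$,*
$$\chi_{e^{-\epsilon n}}\big(Gg/\|Gg\|\big)<\delta.$$

**Proof.** Given $\beta$, take $\delta'\le\min(\delta,1/4)$ from Lemma 6 with parameters $\epsilon/2,\beta$. The event $\mathcal G\cap\{Y\le\log n\}$ has probability $1-o(1)$. On it, if the inequality fails, Lemma 4 shows that $Gg/\|Gg\|$ is $(q,\delta',e^{-\epsilon n/2})$-clustered, with $q=q(\delta')$. Conditionally on $(\sigma,g)$, Lemma 6 bounds the probability of this by $C\beta$. Let $\beta\to0$. ∎

## 6. All singular values but the smallest

Let $x,y$ be independent uniform indices, and put $\sigma'=\sigma\circ(x\,y)$. Then $(\sigma',x,y)$ has the same law as $(\sigma,x,y)$, and
$$M':=M_{\sigma'}=M+\zeta ab^T,\qquad a=e_x-e_y,\quad b=e_{\sigma x}-e_{\sigma y}.\tag{6}$$
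Call a pair $(i,j)$ **$T$-visible** for $M$ if some unit vector $u$ satisfies $\|Mu\|\le e^{-T}$ and $|u_i-u_j|\ge e^{-T/4}$.

Raising small singular values by random local changes is an idea used in [SSS]. The regularized determinant argument below is a variant of one in [HH].

**Lemma 8.** *Let $T\ge C$. Suppose that, for both $M$ and $M^T$,*
$$\mathbb P(T_k\ge t\text{ and an independent uniform pair is not }T\text{-visible})\le p.$$
*Then $\mathbb P(T_{k+1}\ge t)\le4p$.*

**Proof.** Put $\eta=e^{-T}$ and $\Omega=M^*M+\eta^2$. The determinant formula for a rank-two update gives
$$\frac{\det(M'^*M'+\eta^2)}{\det\Omega}=|1+\zeta b^T\Omega^{-1}M^*a|^2+|\zeta|^2\eta^2\,\big(a^T(MM^*+\eta^2)^{-1}a\big)\big(b^T\Omega^{-1}b\big).$$
If $(\sigma x,\sigma y)$ is visible for $M$, with witness $u$, then
$$b^T\Omega^{-1}b\ge|b^Tu|^2/(u^*\Omega u)\ge\tfrac12\eta^{-3/2}.$$
The factor involving $a$ has the same bound if $(x,y)$ is visible for $M^T$. When both hold, the ratio is at least $|\zeta|^2/(4\eta)>1$.

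So, with probability at most $2p$, we have $T_k\ge t$ and the transposition fails to increase the regularized determinant strictly. The same bound holds for the reverse transposition.

If $T_{k+1}(M)\ge t$, interlacing gives $T_k\ge t$ for both $M$ and $M'$. The determinant cannot strictly increase in both directions. ∎

**Proposition 9.** *There is $\alpha>0$ such that, with $\gamma_k=\min(k,n/k)^{-\alpha}$, for all $1\le k<n/2$,*
$$\mathbb P\big(T_{2k+1}\ge12\gamma_kn/k\big)\le C\gamma_k.$$

**Proof.** Take $\alpha=1/(5C_1+10)$. We may assume that $\gamma=\gamma_k$ is small. Put
$$T=\gamma n/k,\quad\delta=\gamma^5,\quad\rho=\delta^{C_1}/8,\quad N=\lfloor1/\gamma\rfloor,\quad r_j=\exp(-2T-j\gamma^{-7}).$$
The choice of $\alpha$ ensures that
$$\delta n\ge\sqrt n,\qquad(N+1)/\rho\le k/2,\qquad r_N\ge e^{-3T},\qquad T\ge(n/k)^{1-\alpha}.$$

Outside probability $C\gamma$, the event $\mathcal G$ holds, $Y\le1/\gamma$, and $z$ avoids the set $Z$ of Lemma 5 with $S=I$. Assume this, and assume $T_{2k}\ge12T$. We show that all but a fraction $2\delta$ of pairs are $12T$-visible. The same argument applies to $M^T$, so Lemma 8 then finishes the proof.

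*Removing nonzero clusters.* Start with the bottom $2k$-space $W$ of $M$. Let $\phi_y$ be the projection of $e_y$ onto $W$. Suppose that for some $j\le N$ and some $y$ with $\|\phi_y\|>2r_j$, more than $\rho n$ indices $y'$ satisfy $\|\phi_y-\phi_{y'}\|\le r_j$. Then replace $W$ by $\{u\in W:u_y=0\}$.

This replacement increases no $\|\phi_i\|$, and it increases $\#\{i:\|\phi_i\|\le r_j\}$ by more than $\rho n$. So there are at most $(N+1)/\rho$ replacements.

At the end $\dim W\ge3k/2$. The increasing sets $U_j=\{y:\|\phi_y\|>2r_j\}$ then satisfy
$$\#\{y':\|\phi_y-\phi_{y'}\|\le r_j\}\le\rho n\qquad(y\in U_j,\ j\le N).\tag{7}$$

*The first set is large.* The restriction map $W\to\mathbb C^{U_0^c}$ has squared Hilbert–Schmidt norm at most $4nr_0^2$. So on some $k$-dimensional subspace of $W$,
$$\|u_{U_0^c}\|\le r_0\sqrt{8n/k}\,\|u\|\le\tfrac14e^{-T}\|u\|.$$
It follows that $M_{U_0}$ has $k$ singular values at most $e^{-T}$. Since $z\notin Z$, we have $|U_0|>\delta n$.

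*The sets grow.* Let $j<N$, and suppose $s=\min(|U_j|,n-|U_j|)\ge\delta n$. Let $u$ be a standard complex Gaussian vector in $W$. Then
$$\mathbb E\|Mu\|^2\le nr_{j+1}^2,\qquad\mathbb E\|u_{U_{j+1}^c}\|^2\le4nr_{j+1}^2.$$
By (7), the expected number of pairs in $U_j^2$ with $|u_y-u_{y'}|\le\rho r_j$ is at most $(\rho+\rho^2)n^2$. By Markov's inequality, some $u$ has at most $8\rho n^2$ such pairs and satisfies
$$\|Mu\|,\ \|u_{U_{j+1}^c}\|\le4\sqrt n\,r_{j+1}\le\rho r_j\sqrt n\,e^{-2C_1\gamma^{-6}}.$$
Thus (ii) and (iii) of Lemma 3 hold with $U=U_j$, $E=U_{j+1}\setminus U_j$, $q=1$ and $r=\rho r_j$. Condition (i) must fail, so $|U_{j+1}|\ge|U_j|+\theta s/2$.

Since $C\log(1/\delta)\le N$, we obtain $|U_N|\ge(1-\delta)n$. By (7), all but a fraction $\delta+\rho$ of pairs satisfy $\|\phi_y-\phi_{y'}\|>e^{-3T}$. These pairs are $12T$-visible. ∎

By (6), the determinant ratio of a transposition is
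$$R_{xy}(\sigma):=\det M_{\sigma\circ(x\,y)}/\det M_\sigma=1+\zeta b^TGa.$$

**Proposition 10.** *We have $T_2/n\to0$ in probability. Moreover, for all $\epsilon,\epsilon',\delta\in(0,1)$, the following hold whp on $\{T_1\ge\epsilon n\}$.*

*(i) The unit right singular vector $u$ for the smallest singular value of $M$ satisfies $\chi_{e^{-\epsilon'n}}(u)<\delta$.*

*(ii) For independent uniform $x,y$, both $|R_{xy}|$ and $\|G(e_x-e_y)\|$ are at least $e^{2\epsilon n/3}$.*

**Proof.** Let $g$ be an independent uniform unit vector. Whp $\|Gg\|\ge e^{T_1}/n$. Fix a small $\epsilon_1>0$. By Proposition 7 with parameter $\epsilon_1/4$, a uniform pair is $\epsilon_1n$-visible whp on $\{T_1\ge2\epsilon_1n\}$. The same holds for $M^T$. Lemma 8 gives $\mathbb P(T_2\ge2\epsilon_1n)\to0$.

Now write $G=e^{T_1}uv^*+G'$, where $u,v$ are unit vectors and $\|G'\|=e^{T_2}$. Whp on $\{T_1\ge\epsilon n\}$, the vector $Gg/\|Gg\|$ is within $e^{-\epsilon n/2}$ of a unimodular multiple of $u$. It suffices to prove (i) for $\epsilon'<\epsilon/2$, and this follows from Proposition 7 with parameter $\epsilon'/2$.

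By transposition, (i) also holds for $v$. Taking $\epsilon'=\epsilon/10$ gives $|b^TGa|\ge e^{4\epsilon n/5}-2e^{T_2}$ whp on the same event. This implies (ii). ∎

## 7. The smallest singular value

A parity obstruction would create a linear relation between solutions for $M$ and solutions for $M^T$. For typical $z$, such a relation overdetermines the permutation unless the solutions have large clusters.

**Lemma 11.** *Let $x,x',y$ be independent uniform indices, and put $u=G(e_x-e_{x'})$. For all $\epsilon,\beta\in(0,1)$ there is $\delta>0$ such that*
$$\limsup_n\mathbb P\big(|R_{xy}-R_{x'y}|\le e^{-\epsilon n},\ \chi_{e^{-\epsilon n/3}}(u)<\delta\big)\le\beta.$$

**Proof.** We may assume the three indices are distinct. Put $v=G^T(e_{\sigma x}-e_{\sigma x'})$ and $\lambda=G_{\sigma x,x}-G_{\sigma x',x'}$. For $i\notin\{x,x'\}$,
$$d_i(z):=R_{x'i}-R_{xi}=\zeta(u_{\sigma i}+v_i-\lambda).\tag{8}$$

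*Step 1: a set of relations independent of $z$.* Each $d_i$ is a ratio of polynomials of degree at most $n$. Hence
$$\psi_i=\frac1{2n}\log\frac{1+e^{2\epsilon n}|d_i|^2}{1+|d_i|^2}$$
belongs to $\mathcal F$. If $|d_i|\le e^{-\epsilon n}$, then $\psi_i\le\epsilon/4$. If $\psi_i\le\epsilon/2$, then $|d_i|\le e^{-\epsilon n/2}$.

By (F3), partition the indices $i\notin\{x,x'\}$ into at most $N(\gamma)$ classes, each of $L^1$-diameter at most $\gamma$ in terms of the $\psi_i$. Let $O$ be the class of $y$. It does not depend on $z$. Put
$$O_1=\{i\in O:|d_i(z)|>e^{-\epsilon n/2}\},\qquad\delta_1=\gamma/N(\gamma).$$
The probability that $|O|<\delta_1n$ is at most $\gamma$. When $|d_y|\le e^{-\epsilon n}$,
$$\frac{|O_1|}{|O|}\le\frac4{\epsilon|O|}\sum_{i\in O}|\psi_i(z)-\psi_y(z)|,$$
and the right side has expectation at most $C\gamma/\epsilon$. Choose $\gamma$ small. After discarding probability $\beta$, we may assume $|O|\ge\delta_1n$ and $|O_1|\le|O|/100$.

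*Step 2: a doubled system.* Define $\mathcal M_O:\mathbb C^{2n}\to\mathbb C^{2n}$ by $\mathcal M_O(u',v')=(f,f')$, where
$$f_i=(Au')_i+\zeta\begin{cases}-u'_{\sigma i},&i\notin O,\\ v'_i,&i\in O,\end{cases}\qquad f'_j=(A^Tv')_j+\zeta\begin{cases}-v'_{\sigma^{-1}j},&j\notin\sigma O,\\ u'_j,&j\in\sigma O.\end{cases}$$
This matrix is determined by $z$, $O$ and $\sigma|_{O^c}$. It equals $\operatorname{diag}(A,A^T)$ plus $\zeta$ times a signed permutation matrix. In both models its norm is at most one, and its determinant is a polynomial in $z$ of degree $2n$ with leading coefficient $\pm1$.

Since $O$ is independent of $z$, (F1) gives $|\det\mathcal M_O|\ge e^{-n\log n}$ whp. Then at most $\sqrt n\log n$ singular values of $\mathcal M_O$ are below $e^{-\sqrt n}$.

Let $\mathcal W$ be spanned by $(\mathbf 1_O,\mathbf 1_{\sigma O})$ and the vectors $(e_i,0)$ and $(0,e_{\sigma i})$ for $i\in O_1\cup\{x,x'\}$. For $i\in O$, equation (8) shows that the coordinates $f_i$ and $f'_{\sigma i}$ of $\mathcal M_O(u,v)$ both equal $\zeta\lambda+d_i$. For $i\notin O\cup\{x,x'\}$, both vanish. Hence
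$$\operatorname{dist}(\mathcal M_O(u,v),\mathcal W)\le\sqrt{2n}\,e^{-\epsilon n/2}.$$
Let $L_0$ be the bottom $\lfloor|O|/8\rfloor$-space of $\mathcal M_O$ followed by projection onto $\mathcal W^\perp$. Since $\dim\mathcal W+\sqrt n\log n\le\lfloor|O|/8\rfloor$, (F4) gives
$$\operatorname{dist}((u,v),L_0)\le\sqrt{2n}\,e^{\sqrt n-\epsilon n/2}.$$

*Step 3: counting.* Put
$$L=\{(\zeta^{-1}(Au')_O,\ u'_{\sigma O}):(u',v')\in L_0\},\qquad w=u_{\sigma O},\qquad\tau=\sigma|_O.$$
Since $(Mu)_O=0$, the distance condition of Lemma 2 holds with $r=e^{-\epsilon n/3}$. If $\chi_r(u)<\delta$, then $\chi_r(w)\le\delta/\delta_1^2$.

The space $L$ is determined by $z$, $\sigma|_{O^c}$ and the data $(x,x',O,O_1,\sigma O_1)$. These data have at most $n^28^n$ possible values. For each value, build $L$ from it and apply Lemma 2, conditioning only on $z$ and $\sigma|_{O^c}$. For small $\delta$, the union bound is
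$$n^28^n\big(C(\delta/\delta_1^2)^{1/4}\big)^{\delta_1n}=o(1).\qquad∎$$

**Proposition 12.** *We have $T_1/n\to0$ in probability.*

**Proof.** Suppose that $\mathbb P(T_1\ge\epsilon n)\ge\beta>0$ along a subsequence, where $\epsilon<1$. Take independent uniform $x_1,x_2,x_3$. They are distinct whp.

For $j=2,3$ put $\sigma_j=\sigma\circ(x_1\,x_j)$ and $a_j=e_{x_1}-e_{x_j}$. Let $\sigma_+,\sigma_-$ be the compositions of $\sigma$ with the two 3-cycles on these indices. Each of these permutations is uniform, conditionally on the indices and $z$. Define
$$\mathcal E=\{T_1(\sigma_+)\ge\epsilon n,\ T_1(\sigma_-)\ge\epsilon n\}.$$
We have
$$\{\sigma_+,\sigma_-\}=\{\sigma_2\circ(x_1\,x_3),\ \sigma_2\circ(x_2\,x_3)\}.$$
The two permutations on the right are i.i.d. given $(\sigma_2,x_3,z)$. By Cauchy–Schwarz, $\mathbb P(\mathcal E)\ge\beta^2-o(1)$.

Apply Proposition 10(ii) at $\sigma_+$ and at $\sigma_-$. Whp on $\mathcal E$,
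$$|R_{x_1x_3}(\sigma_2)|,\ |R_{x_2x_3}(\sigma_2)|\le e^{-2\epsilon n/3}.$$
The same holds with the indices $2$ and $3$ exchanged.

Now apply Lemma 11 at $\sigma_2$ and at $\sigma_3$, with parameters $\epsilon/2$ and $\beta^2/4$, and then Lemma 4. We obtain a constant $q$ and an event $\mathcal E'\subset\mathcal E$ of probability at least $\beta^2/3$ on which both vectors
$$w_j=M_{\sigma_j}^{-1}a_j\qquad(j=2,3)$$
are $(q,1/10,e^{-\epsilon n/7})$-clustered.

By (6), $M_\sigma w_j$ is a multiple of $a_j$. So $Ga_j$ is a multiple of $w_j$, where $G=M_\sigma^{-1}$. Since $\|w_j\|\ge1$, the unit vectors $Ga_j/\|Ga_j\|$ are clustered with the same parameters.

By (2) and Proposition 7 with parameter $\epsilon/100$, it follows that whp on $\mathcal E'$,
$$\|Ga_j\|\le\sqrt2\,e^{\epsilon n/100}\qquad(j=2,3).$$
Proposition 10(ii) with parameter $\epsilon/50$ then gives $\|G\|\le e^{\epsilon n/50}$ whp on $\mathcal E'$.

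Let $u$ be the unit right singular vector for the smallest singular value of $M_{\sigma_+}$. The vector $(M_\sigma-M_{\sigma_+})u$ is supported on $\{x_1,x_2,x_3\}$, has sum zero, and has entries of modulus at most one. Thus, for some $|\alpha_2|,|\alpha_3|\le1$,
$$u=\alpha_2Ga_2+\alpha_3Ga_3+GM_{\sigma_+}u,\qquad\|GM_{\sigma_+}u\|\le e^{-49\epsilon n/50}.$$
Intersecting the clusters of $Ga_2$ and $Ga_3$ shows that $u$ is $(q^2,1/5,e^{-\epsilon n/8})$-clustered whp on $\mathcal E'$. By (2), this contradicts Proposition 10(i) at $\sigma_+$. ∎

## 8. Proofs of the main results

### The theorem

Fix $\beta>0$, and let $k_0$ be a large power of two. The sum of $\gamma_k$ over dyadic $k\in[k_0,n/k_0]$ is at most $Ck_0^{-\alpha}$. By Proposition 9, outside probability $Ck_0^{-\alpha}$,
$$\sum_{2k_0<i\le n/k_0}T_i\le\sum_k2k\,T_{2k+1}\le Ck_0^{-\alpha}n.$$
By Proposition 12, the first $2k_0$ terms sum to $o(n)$ in probability. Since $\mathbb EY^2\le C$, we can choose $k_0\ge1/\beta$ so that
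$$\limsup_n\ \mathbb E\,\frac1n\sum_{i\le n/k_0}T_i\le\beta.$$
For $i>n/k_0$ we have $T_i\le k_0Y$. So for $\eta\le1$, the integrand in (1) satisfies
$$0\le\frac1{2n}\sum_i\log(1+\eta^2e^{2T_i})\le\frac1{k_0}+\frac1n\sum_{i\le n/k_0}T_i+\min\big(1+Y,\ \eta^2e^{2k_0Y}\big).$$
The expectation of the last term tends to zero with $\eta$, uniformly in $n$. As $\beta$ is arbitrary, this proves (1) on $\mathcal A$.

On $|z|<z_0$ the integrand is at most $1+Y$, so (F1) bounds its integral by an absolute constant times $z_0$. On $|z|>1/2$ the integrand is at most $8\eta^2$. Letting $z_0\to0$ proves (1).

The integrand is monotone in $\eta$, and the sequence $B_n$ was arbitrary. Hence (1) holds uniformly over all admissible $B_n$. We may therefore condition on a random $B_n$.

Suppose $P_n\to p$ in $*$-moments. For fixed $\eta$, polynomial approximation shows that $\frac1{2n}\log\det(|P_n-z|^2+\eta^2)$ converges in probability in $L^1_{\rm loc}$ to $\frac12\varphi(\log(|p-z|^2+\eta^2))$. As $\eta\downarrow0$, the latter decreases in $L^1_{\rm loc}$ to the logarithmic potential of $\mu_p$.

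By (1), $\frac1n\log|\det(P_n-z)|$ converges in probability in $L^1_{\rm loc}$ to that potential. Taking Laplacians completes the proof. ∎

### Corollary A

Let the configuration model have $N$ vertices and $n$ edges. Its matrix is $X=D_+\Pi D_-$. Here $D_-$ is the $n\times N$ incidence matrix of incoming half-edges, and $D_+$ is the weighted $N\times n$ incidence matrix of outgoing half-edges. For the random walk, the weight at a vertex is the reciprocal of its out-degree.

The matrix $D_-D_+$ has one rectangular block for each vertex. Both sides of each block lie in $[2,\Delta]$, and its entries are bounded above and away from zero. So the theorem applies to $\Pi D_-D_+$.

Regard $D_+$ and $\Pi D_-$ as square matrices indexed by the vertices and edges together. They are bounded local operators on the graph. By the standard local convergence of the configuration model, they converge jointly in $*$-moments to the corresponding operators $d_+,d_-$ on the Galton–Watson tree.

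The matrices $X\oplus0_n$ and $0_N\oplus\Pi D_-D_+$ have the same eigenvalues, and $\mu_{d_+d_-}=\mu_{d_-d_+}$ by [Br]. Removing the added zeros proves the claim for $X$.

For bounded degrees, the graph is simple with probability bounded away from zero. Conditioning on this event gives the uniform model. ∎

### Corollary B

It suffices to identify the $*$-moments. By [ACDGM, Theorem 2.2], bounded deterministic matrices and $\{\Pi,\Pi^{-1}\}$ are asymptotically free over the diagonal. In particular, an alternating product of polynomials in the two families, each with its diagonal removed, has normalized trace tending to zero in probability. The coefficients may be diagonals of words in these matrices.

Consider a product $H_0\Pi^{\epsilon_1}H_1\cdots\Pi^{\epsilon_r}H_r$, where $r\ge1$, $\epsilon_i=\pm1$, and the $H_i$ are polynomials in $B,B^*$. Suppose $H_i$ has zero diagonal whenever $\epsilon_i\ne\epsilon_{i+1}$.

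Split every other $H_i$ into its diagonal and off-diagonal parts. A run of $j$ equal powers of $\Pi$, separated by diagonal matrices, has diagonal supported on the $o(n)$ fixed points of $\sigma^j$. So the quoted theorem shows that the normalized trace of the product tends to zero.

In a word in $\Pi B$ and its adjoint, the matrix at each sign change is a polynomial in $BB^*$ or $B^*B$. By hypothesis, it is a scalar plus a matrix with zero diagonal. The scalar term cancels two permutation factors and leaves a shorter word of the same kind.

Induction on $r$ now computes every limiting $*$-moment from the moments of $\nu$. By freeness, the same recursion computes the $*$-moments of $uh$. ∎

### Corollary C

By Nica's theorem [Ni], each nontrivial reduced word in independent uniform permutations has $O(1)$ expected fixed points. This gives convergence in $*$-moments to free Haar unitaries.

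Write $Q$ as a combination of distinct reduced words, and subtract its constant term. If nothing remains, the matrix is unitary and the claim follows from its moments.

Otherwise, outside $O(1)$ indices in expectation, the words of $Q$ send an index $x$ to distinct indices different from $x$, and so do their inverses. Thus $B=Q(\Pi^{(1)},\dots,\Pi^{(d)})$ satisfies hypothesis (b) with probability tending to one. ∎
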